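# New Bound for Four-Point Patterns with Matrix Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that any set $A\subset\mathbf Z^2$ with $\sum_{a\in A\setminus\{0\}}1/\|a\|^2=+\infty$ contains the four vertices of a square. This is Graham's conjecture with the square allowed to be tilted. It follows from a quasi-polynomial density bound for all patterns $x+M_0h,\dots,x+M_3h$ in $\mathbf Z^d$, where the $M_j$ are integer matrices with nonsingular differences.

## 1. Introduction

Bloom and Sisask [2] proved that a set of integers with divergent reciprocal sum contains a three-term progression. Pilatte [13] extended their argument to matrix coefficients, and deduced that a set $A\subset\mathbf Z^2$ with $\sum 1/\|a\|^2=+\infty$ contains an isosceles right triangle. Quasi-polynomial bounds are now known for three points, by the work of Kelley and Meka [10] and of Jaber, Liu, Lovett, Ostuni and Sawhney [8].

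As recalled in [13], Graham conjectured that the same hypothesis forces an axis-parallel square. Even when the square may be tilted, the bound available for square-free subsets of $\{1,\dots,N\}^2$ is Prendiville's $N^2(\log\log N)^{-c}$ [14], which is far too weak for this purpose. In one dimension, Green and Tao [7] saved a small power of $\log N$ for four-term progressions, and a recent preprint of OpenAI [12] gives quasi-polynomial bounds for every length. These results concern collinear patterns.

We obtain a quasi-polynomial bound for four points in any dimension.

**Theorem 1.1.** *Let $M_0,\dots,M_3$ be $d\times d$ integer matrices such that $M_i-M_j$ is nonsingular for $i\ne j$. If $A\subset\{1,\dots,N\}^d$ contains no pattern*
$$x+M_0h,\quad x+M_1h,\quad x+M_2h,\quad x+M_3h\qquad(h\neq0),\tag{1}$$
*then*
$$|A|\ll N^d\exp\big(-(\log N)^c\big).$$
*Here $c>0$ is absolute, and the implied constant depends on the matrices.*

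**Corollary 1.2.** *If $A\subset\mathbf Z^d$ and $\sum_{a\in A\setminus\{0\}}\|a\|^{-d}=+\infty$, then $A$ contains infinitely many patterns (1).*

**Example 1.3.** Every $A\subset\mathbf Z^2$ with $\sum_{a\in A\setminus\{0\}}\|a\|^{-2}=+\infty$ contains the vertices of infinitely many squares.

More generally, the triangle theorem of [13] holds for quadrilaterals.

**Corollary 1.4.** *Let $\Lambda\subset\mathbf C$ be a lattice closed under multiplication, and let $p_0,\dots,p_3\in\Lambda$ be distinct. Any $A\subset\Lambda$ with $\sum_{a\in A\setminus\{0\}}|a|^{-2}=+\infty$ contains infinitely many directly similar copies of $\{p_0,\dots,p_3\}$.*

*Proof.* Apply Corollary 1.2, with $M_j$ the matrix of multiplication by $p_j$ in a basis of $\Lambda$. ∎

**Remark 1.5.** By Behrend's construction, the shape of the bound cannot be improved for all patterns. For squares the truth may be smaller; Korsky [11] constructs examples with $N^{1.365}$ points. Axis-parallel squares have singular differences $M_i-M_j$, so we do not prove Graham's original conjecture. Our argument also does not reach five points.

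**Overview of the paper.** Section 2 reduces to a finite group. Sections 3 and 4 develop linear and bilinear tools. Section 5 contains two matrix inequalities, and Section 6 carries out the density increment.

**Comparison with earlier proofs.** We increase the density by a constant factor on a set defined by linear and quadratic conditions. The number of new conditions of either kind must not depend on how many of that kind are already present. Schemes of this type appear in [7] and [12]. We know the method of [12] only from the summary [18], which also describes the idea of turning a deficit of patterns into a surplus. We use no result from [12].

Our surplus is measured in the Schatten $3$-norm. This norm controls triangle counts, is controlled by averages over large rectangles, and is uniformly smooth. Smoothness lets us reverse the sign of a deficit at only second-order cost, in the spirit of Pisier's work on $K$-convexity.

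Sifting and the use of rectangles come from [9, 10]. The removal of sparse weights is a form of densification [3]. The linearisation and symmetry arguments adapt those of Gowers [4], Green and Tao [6, 7] and Sanders [15]. The simultaneous choice of several densities is Bourgain's device, as used in [2, 13].

## 2. Application to Lattices

Replacing $x$ by $x+M_0h$, we assume from now on that $M_0=0$.

**Theorem 2.1.** *There is an absolute constant $C$ such that, if $N$ is a large prime and $L=(\log N)^{1/C}$, then every subset of $(\mathbf Z/N\mathbf Z)^d$ of density at least $2e^{-L}$ contains a pattern (1).*

*Proof of Theorem 1.1 and Corollary 1.2.* Restrict $A$ to its most popular class modulo $\det M_1$. Reduce it modulo a prime between $C_1N$ and $2C_1N$, where $C_1$ is a large constant. A pattern $a_0,\dots,a_3$ in the reduced set satisfies
$$\det(M_1)(a_j-a_0)=M_j\operatorname{adj}(M_1)(a_1-a_0)$$
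modulo the prime, and hence over $\mathbf Z$. It is therefore a pattern in $A$, with $h=M_1^{-1}(a_1-a_0)\in\mathbf Z^d$. This gives Theorem 1.1.

If a set has only finitely many patterns, delete their points and apply Theorem 1.1 to dyadic boxes. The series in Corollary 1.2 then converges. ∎

## 3. Notation and Linear Density Increments

**Notation 3.1.** Put $G=(\mathbf Z/N\mathbf Z)^d$ and $n=\big(2\prod_{i<j}\det(M_i-M_j)\big)^2$. Characters are homomorphisms to $\mathbb T=\mathbf R/\mathbf Z$, and $e(\theta)=e^{2\pi i\theta}$. On $\mathbb T^m$ and $\mathbf Z^m$, $|\cdot|$ is the $\ell^1$ distance to $0$. Implied constants may depend on the matrices, but the exponent in an expression $p^{O(1)}$ is absolute. The notation $o(1)$ refers to $L\to\infty$.

All ranks, heights, sizes and parameters $p,P,T$ below are bounded by fixed powers of $L$, as we check at the end. We use only that their fixed powers, and those of $\log N$, are at most $e^{L/10}$. Events of probability below $\exp(-e^{L/3})$ can then be ignored, and their complements are said to hold *almost surely*.

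**Notation 3.2 (Gauges).** We use smooth Bohr sets. A *gauge* is a function
$$\|x\|=\sum_{\xi\in\Gamma}W_\xi|\xi(x)|,\qquad W_\xi\ge1,$$
that vanishes only at $0$. Its *rank* is $|\Gamma|$ and its *height* is $\max\log(2W_\xi)$. Let $\mu_r$ be the probability measure proportional to $e^{-\|x\|/r}$, and let $\mu=\mu_1$.

A *$k$-refinement* is a gauge $W\|x\|+\sum_{j\le k}W_j|\xi_j(x)|$ with $1\le W,W_j\le e^k$. A *$k$-cell* is a translate of the measure of a $k$-refinement. We need three facts.

**(G1)** If $x\sim\mu_r$, then $\|x\|\le e^{L/2}r$ almost surely. Translation by $t$ changes $\mu$ by a factor at most $e^{\|t\|}$. Hölder's inequality gives $\mathbf E_\mu e^{r\|x\|}\le|G|^r$ for $0<r<1$. Hence, if $\|\cdot\|'\ge\lambda\|\cdot\|$ with $\lambda\ge e^L$, then $\mu*\mu'=(1+O(e^{L/2}/\lambda))\mu$ pointwise. To *localise* $x\sim\mu$ is to replace it by $x_0+x'$, with $x'\sim\mu'$ and $x_0$ chosen by averaging.

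**(G2)** The function $e^{-W|\theta|}$ on $\mathbb T$ has nonnegative Fourier coefficients and mean at least $1/(2W)$. Thus $\mu$ is positive definite, and its atoms are at most $e^{\mathrm{rank}\cdot\mathrm{height}}/|G|$. The measure of a $k$-refinement is $\mu_{1/W}$ times a linear combination of characters whose coefficients have sum at most $e^{O(k^2)}$.

**(G3)** Put $|\xi|_*=\sup_{y\ne0}|\xi(y)|/\|y\|$. Translating $\mu_r$ shows that $|\xi|_*\ll1/(r|\widehat{\mu_r}(\xi)|)$.

For the rest of this section, $p\ge L$ and $\varepsilon$ is a small constant. A probability measure is *$p$-dense* if it is at most $e^p$ times a translate of some $\mu_r$ with $e^{-p}\le r\le1$.

We quote Schoen and Sisask [16, Theorem 5.4]. Let $X,Y,Z\subset G$ with $\eta=|Y|/|Z|\le1$. Let $B$ be a regular Bohr set of rank $D$ and radius $\delta$ with $|X+B|\le K|X|$. One can add $D'\ll_\varepsilon\log^3(2/\eta)\log(2K)$ frequencies to obtain a Bohr set $B'$, of radius $\gg_\varepsilon\delta\eta^{1/2}/(D^2D')$, such that translation by any element of $B'$ changes $t\mapsto\mathbf P_{x\in X,y\in Y}(x+y+t\in Z)$ by at most $\varepsilon$ everywhere.

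**Lemma 3.3.** *If $u,v$ are independent with $p$-dense laws and $\mathbf P(u+v\in Z)\ge1-\varepsilon$, then $Z$ has measure at least $1-4\varepsilon$ on a $p^{O(1)}$-cell. In particular, if $S$ supports a $p$-dense measure, then $2S-2S$ contains the unit ball of a $p^{O(1)}$-refinement.*

*Proof.* Take the frequencies $2^j\xi$ with $\xi\in\Gamma$ and $2^j\le W_\xi$. Their Bohr set of small radius $\delta$ lies between the gauge balls of radii $\delta/10$ and $e^{L/2}\delta$. Choose regular Bohr sets $B_1,B_2,B_3$ of this kind, with radii about $e^{-2p},e^{-3p},e^{-4p}$.

The law of $u$ is a mixture of its restrictions to translates of $B_1$, and hence of uniform measures on their level sets. Level sets of relative density below $e^{-2p}$ have total weight $o(1)$. Treat $v$ likewise, using $B_2$. We obtain $Y$ and $X$, of density at least $e^{-2p}$ in translates of $B_1$ and $B_2$, with $\mathbf P(x+y\in Z)\ge1-2\varepsilon$.

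Intersect $Z$ with $X+Y$. If necessary, keep only the best half of $Y$, so that $|Y|\le|Z|$. Apply the quoted theorem with $B=B_3$, and average over a refinement whose measure is concentrated on $B'$.

For the last assertion take $Z=S+S$. By (G1), it meets its translate by any $t$ of refined gauge at most $1/10$. ∎

We also use the following observation. Suppose $S$ has measure at least $e^{-p}$ on a translate of $\mu$. Repeatedly pass to an $R$-cell on which its measure grows by a factor $1+\varepsilon$. This stops at an $O(pR)$-cell $x_1+\mu^{(1)}$, where $S$ has measure $\delta\ge e^{-p}$. The function $\sigma(t)=\delta^{-1}1_S(x_1+t)$ has mean at most $1+\varepsilon$ on every $R$-cell of $\mu^{(1)}$. We call it an *$R$-spread piece* of $S$.

**Lemma 3.4.** *Let $0\le F\le e^p$, and let $u,v$ be independent with $p$-dense laws. If $\mathbf EF(u+v)\ge\beta\ge1$, then $F$ has mean at least $(1-\varepsilon)\beta$ on a $p^{O(1)}$-cell.*

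*Proof.* It suffices to lose a factor $1-O(\varepsilon)$. Fix an even $s\asymp p/\varepsilon$. For a refinement $\mu^{(1)}$, let $\mu^{(2)}=\mu^{(1)}_{e^{-2p}}$ and
$$[F]^{2s}=\mathbf E_{t,t'\sim\mu^{(2)}}\big(\mathbf E_{y\sim\mu^{(1)}}F(y+t)F(y+t')\big)^s.$$
We claim that, if $0\le F\le e^{3p}$ and $[F]\ge1/2$, then $F$ has mean at least $(1-O(\varepsilon))[F]$ on an $R$-cell of $\mu^{(1)}$, where $R=p^{O(1)}$.

Let $Z=\{x:\mathbf E_yF(y)F(y+x)\ge(1-2\varepsilon)[F]^2\}$. Tilt the law of $(t,t')$ by the displayed $s$-th power. Then $t-t'\in Z$ with probability $1-o(1)$. The tilted law is a mixture, over $y_1,\dots,y_s$, of the Cartesian squares of the measures $\mu^{(2)}(t)\prod_iF(y_i+t)$. Those of mass below $e^{-s}$ contribute $o(1)$. So Lemma 3.3 applies to one of the others, and gives a cell on which $\mathbf E_x\mathbf E_yF(y)F(y+x)\ge(1-O(\varepsilon))[F]^2$. The claim holds for $\mu^{(1)}$ or for a translate of this cell.

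Now $\{v:\mathbf E_uF(u+v)\ge(1-\varepsilon)\beta\}$ has measure at least $e^{-3p}$ on a translate of some $\mu_r$. Take an $R$-spread piece $(\sigma,\mu^{(1)})$ of it. Apply Hölder's inequality in $u$, then replace $u$ by $u+t-t'$ and $y$ by $y+t'$. For some $u_0$ we get
$$\big((1-O(\varepsilon))\beta\big)^s\le\mathbf E_{t,t'}\big(\mathbf E_y\sigma(y+t')F(u_0+y+t)\big)^s\le[\sigma]^s[F(u_0+\cdot)]^s.$$
The last step is Cauchy–Schwarz after expanding the power. The claim gives $[\sigma]\le1+O(\varepsilon)$, and a second application finishes the proof. ∎

## 4. Bilinear Forms

A gauge is *balanced* if $\|x\|=\sum_i\|x_i\|_0$ for a gauge $\|\cdot\|_0$ on $\mathbf Z/N\mathbf Z$. Then $\|Cx\|\ll\|x\|$ for each fixed integer matrix $C$.

To *enlarge* a gauge *at cost $k$* is to replace it by a larger balanced one, increasing rank and height by at most $k$. Any $k$-refinement is dominated by an enlargement of cost $O(k)$. So is the *division* $k'\|x/k'\|$, for an integer $1\le k'\le e^k$ smaller than $N$.

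**Definition 4.1.** Take a finite list of maps $\beta:(\mathbf Z/N\mathbf Z)^2\to\mathbb T$, each a character in its second variable, with an involution $\beta\mapsto\beta^\top$ such that
$$|\beta(x,y)-\beta^\top(y,x)|\le\|x\|_0+\|y\|_0.$$
The vector $b(x,y)=(\beta(x_i,y_j))_{\beta,i,j}\in\mathbb T^m$ is a *system* of size $m$. We write $Q(x)=b(x,x)$. A *$\rho$-weight* is a function $W:\mathbb T^m\to(0,1]$ such that $\log W$ is $\rho^{-1}$-Lipschitz.

The following hold up to errors $O(m)$ times the largest gauge of the arguments. The map $b$ is bilinear. The vector $b(Cx,C'y)$ is the image of $b(x,y)$ under an integer matrix of bounded norm. Finally, $c\cdot b(y,x)=c^\top\cdot b(x,y)$, where $c\mapsto c^\top$ permutes coordinates, and here the error is multiplied by $|c|$.

**Definition 4.2.** Let $T\ge L+m$, and let $\delta,\delta'$ be independent, each $n$ times a sample of $\mu_{e^{-10T}}$. The system is *$T$-generic* if there is a subspace $V\subset\mathbf Q^m$ such that, for all $c\in\mathbf Z^m$ with $|c|\le e^T$:

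- (a) if $c\in V$, then $|c\cdot b(x,y)|\le\|x\|+\|y\|$;
- (b) if $c+c^\top\in V$, then $|c\cdot Q(x)|\le\|x\|$;
- (c) if $c\notin V$, then $|\mathbf E\,a(\delta)a'(\delta')e(c\cdot b(\delta,\delta'))|\le e^{-T}$ for all $1$-bounded $a,a'$.

**Lemma 4.3.** *If $\log N\ge T^3$, any system becomes $T$-generic after an enlargement of cost $T^{O(1)}$.*

*Proof.* Suppose $V$ is spanned by independent vectors $c_i$, of size at most $e^T$, that satisfy (a). Initially $V=0$. By Cramer's rule there is an integer $1\le\Delta\le e^{O(mT)}$ such that, for all integral $c\in V$ with $|c|\le2e^T$, the vector $\Delta c$ is a combination of the $c_i$ with integer coefficients $e^{O(mT)}$. Divide the gauge by $2\Delta$ and multiply it by $e^{O(mT)}$. This ensures (a) and (b), because
$$c\cdot b(x,y)=\Delta c\cdot b(x,y/\Delta),\qquad c\cdot Q(x)\approx2(c+c^\top)\cdot Q(x/2).$$

Suppose (c) fails for some $c$. Put $\phi(x,y)=c\cdot b(nx,ny)$ and $r=e^{-10T}$. By Cauchy–Schwarz and (G3), there are $x'$ and a set $S$ with $\mu_r(S)\ge e^{-3T}$ such that $|\phi(x,\cdot)-\phi(x',\cdot)|_*\le e^{13T}$ for $x\in S$. Hence $|\phi(t,y)|\ll e^{13T}\|y\|+e^{-T}$ for $t\in2S-2S$.

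By Lemma 3.3, $|\phi|\le1/10$ when both variables lie in the unit ball of a $T^{O(1)}$-refinement $\|\cdot\|'$. Taking multiples of $y$ gives $|\phi(t,y)|\ll\|y\|'$ there. After balancing, dividing by $n$ and rescaling, $c$ satisfies (a). Add it to the list. This happens at most $m$ times. ∎

From now on $P\ge L+m$, and $T$ is at least a sufficiently large absolute power of $P$. A positive number is *moderate* if its logarithm is at most $P^{O(1)}$ in absolute value. A function is *tame* if it has a moderate bound. A quantity is *negligible* if it is $O(\exp(-T^c))$ for an absolute $c>0$. The exponents in moderate bounds never depend on the choice of $T$.

A point is *small* if $\|x\|\ll e^{-3T}$. A variable is *admissible* if it has the form $x_0+Cx$, where $x_0$ is small, $x\sim\mu_r$ with $e^{-5T}\le r\le e^{-4T}$, and $C$ is a bounded integer matrix with $nC^{-1}$ integral. Its law changes negligibly on adding a bounded integer matrix times $\delta$.

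**Lemma 4.4.** *Let $b$ be $T$-generic, and let $W$ be a $\rho$-weight with $\rho$ moderate. There are constants $\lambda,\lambda'$ and a $\rho$-weight $W^\sharp$ such that the following are negligible, for independent admissible $x,y$, small $x_0$ and tame $a,a',F$:*

1. $\mathbf E\,a(x)a'(y)\big(W(b(x,y))-\lambda\big)$;
2. $\mathbf E\,a(\delta)a'(\delta')\big(W(Q(x_0+\delta+\delta'))-\lambda'\big)$;
3. $\mathbf E\,a(x)a'(y)F(x+y)\big(W(2b(x,y))-W^\sharp(b(x,y)+b(y,x))\big)$.

*If $W$ has nonnegative Fourier coefficients, then $\lambda,\lambda'\ge\int W$.*

*Proof.* Let $\lambda$ and $\lambda'$ be the means of $W$ on the annihilators of $V\cap\mathbf Z^m$ and $\{c:c+c^\top\in V\}$. Let $W^\sharp$ be the average of the translates of $W$ by the annihilator of $\{c:c-c^\top\in V\}$.

Taking Fejér means of degree $\exp(T^{1/3})$, it suffices to treat single characters $c$, with error $O(e^{-T/2})$. Characters in the respective lattices cancel, by (a) and (b). For the other characters, (2) follows from (c), and so does (1) after shifting $x,y$ by $\delta,\delta'$.

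For (3), replace $x$ by $x+\delta$ and apply Cauchy–Schwarz, duplicating $\delta$ and removing $a'$. Then replace $y$ by $y-\delta-\delta'$. For fixed $x,y$, what remains is a function of $\delta$, times a function of $\delta'$, times $e(-2(c-c^\top)\cdot b(\delta,\delta'))$. Apply (c). ∎

A tame kernel $\nu(x,y)\ge0$ is *quasirandom* if $\mathbf E\,a(x)a'(y)(\nu-1)$ is negligible for all tame $a,a'$. This property survives multiplying the laws of $x,y$ by tame densities. By (1), $W(b(x,y))/\lambda$ is quasirandom when $\lambda$ is moderate.

When $\lambda'$ is moderate, we call $\nu=W(Q)/\lambda'$ *flat*. By (2), $\nu(x+y)$ is then quasirandom. Moreover,
$$\mathbf E(\nu(x)-1)\Psi(x)\quad\text{is negligible}\tag{2}$$
whenever $x$ is admissible and $\Psi$ is a character times a product of $P^{O(1)}$ convolutions $\mathbf E_va(v)F(Cx+v)$, with $v$ admissible and $a,F$ tame. Indeed, replacing $x$ by $x+\delta+\delta'$ and each $v$ by $v-C\delta'$ separates the variables. By (G2), the law of $x$ in (2) may also be a $P^{O(1)}$-cell with small centre.

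We now turn large Fourier coefficients into a system.

**Lemma 4.5.** *Let the gauge be balanced, let $p\ge L+s$, and let $F,J$ be $1$-bounded. Suppose $\mu(H)\ge e^{-p}$ and $\varphi:H\to\widehat G^s$ satisfies*
$$\big|\mathbf E_{y\sim\mu}F(h+y)J(y)e(\varphi_j(h)(y))\big|\ge e^{-p}\qquad(h\in H,\ j\le s).$$
*After an enlargement $\|\cdot\|'$ of cost $p^{O(1)}$, there are a system of size $O(s)$, sums $\Phi_j$ of $d^2$ of its entries, and a set $H'\subset H$ of measure $\exp(-p^{O(1)})$ on a translate of $\mu'$, such that*
$$|(\varphi_j(h)-\varphi_j(h'))(y)-\Phi_j(h-h',y)|\le\|h-h'\|'+\|y\|'\qquad(h,h'\in H').$$

*Proof.* Multiply the $s$ inequalities, and regard $\varphi(h)$ as a character of $G^s$, equipped with the sum gauge. Replace $p$ by $ps$. Write $K$ for varying quantities $e^{O(p)}$.

By pigeonholing, every dyadic range of radii contains a ball whose size at most doubles when its radius grows by a factor $1+e^{-L}$. Choose such balls $B_1,B_2,B_3$, with sufficiently small radii $1/K$ and successive ratios below $e^{-2L}$.

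**Additive quadruples.** Replace $y$ by $y+k$, with $k\sim\mu_{1/K}^{\otimes s}$, and apply Cauchy–Schwarz to duplicate $k$. Average over $h\in H$. Replace $h$ by $h+h_1+h_2$ and each $y_j$ by $y_j-h_2$, with $h_i\in B_i$. The $F$-factors no longer involve $h_2$, and the $J$-factors do not involve $h_1$. Two more applications of Cauchy–Schwarz remove them.

By (G3), for some $h$, a proportion $1/K$ of the parallelograms $h+\{h_1,h_1'\}+\{h_2,h_2'\}$ lie in $H$ and have alternating $\varphi$-sum of dual norm at most $K$. Rescale the dual norm to make this bound $1$, and fix $h_1',h_2'$. On a bipartite graph of density $1/K$ in $B_1\times B_2$, we get
$$\varphi^{(1)}(h_1)+\varphi^{(2)}(h_2)=\varphi(h+h_1+h_2)+O(1),$$
where $\varphi^{(2)}(h_2)=\varphi(h+h_1'+h_2)$.

**Small sumsets.** By the Balog–Szemerédi–Gowers path lemma [17, Corollary 6.20], there are $H_i\subset B_i$ of density $1/K$ such that each pair $(h_1,h_2)\in H_1\times H_2$ is joined by at least $|B_1||B_2|/K$ paths $h_1,v,u,h_2$. Restrict $H_2$ to a translate of $B_3$ on which it has density $1/K$.

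Fix $h_1+h_2$. The pair $(h_1+v,u+v)$ then has at most $4|B_1||B_2|$ possible values, and it determines $\varphi^{(1)}(h_1)+\varphi^{(2)}(h_2)$ up to $O(1)$. So these sums lie in $K$ balls of radius $O(1)$.

Choose a dual ball $E$, of radius $R\in[1,e^L]$, whose size at most doubles on adding this $O(1)$ to its radius. Put
$$\Gamma_1=\{(x,\varphi^{(1)}(x)+\theta):x\in H_1,\ \theta\in E\},\qquad\Gamma_2=\{(x,\varphi^{(2)}(x)):x\in H_2\}.$$
Then $|\Gamma_1+\Gamma_2|\le K|\Gamma_1|$. Plünnecke's theorem [17, §6.5], applied repeatedly to the uncovered part of $\Gamma_1$, gives $X\subset\Gamma_1$ with $|X|\ge|\Gamma_1|/2$ such that $Y=X+6\Gamma_2$ has $|Y|\le K|X|$.

Call a fibre of $Y\to G$ *light* if it has at most $2|E||Y|/|X|$ points. At least half of each $X+\gamma$, for $\gamma\in6\Gamma_2$, lies in light fibres. Suppose $\gamma-\gamma'=(0,\theta)$ with $\gamma,\gamma'\in6\Gamma_2$. Then $X+\gamma$ and $X+\gamma'$ supply at least $|X|^2/(4|B_1|)$ pairs in common light fibres, with differences in $\theta+E-E$. There are at most $K|E||Y|$ pairs in light fibres altogether. Hence all such $\theta$ lie within $4R$ of a set of $K$ points.

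**Removing the exceptions.** Choose $O(p)$ independent samples $y$ of $\mu_r^{\otimes s}$, where $r=1/K$ is so small that characters of dual norm $4R$ almost surely satisfy $|\theta(y)|\le10^{-3}$. By (G3), a character whose dual norm exceeds a suitable $K$ has $|\theta(y)|\ge1/10$ with probability at least $1/3$. We may thus assume that the samples detect all such characters among the $K$ centres.

Restrict $H_2$ to a subset of density $1/K$ on which each $\varphi^{(2)}(x)(y)$ lies in an arc of length $10^{-3}$. Now $\varphi^{(2)}$ respects equalities of six-fold sums, up to dual norm $K$. By Lemma 3.3, $2H_2-2H_2$ contains the unit ball of a $p^{O(1)}$-refinement. Define $\Phi$ on this ball by choosing four-term representations. Up to dual norm $K$, it is additive and agrees with differences of $\varphi$ on $H'=h+h_1'+H_2$.

**Transposition.** Balance and rescale the gauge, and split $\Phi$ into coordinates. This gives $sd^2$ maps $\beta(t,y)$ that are characters in $y$ and are additive for $\|t\|\le1$, with error $\|y\|$. It remains to construct $\beta^\top$.

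Fix $y$ with $\|y\|$ below a small constant, and let $U=e(\beta(\cdot,y))\mu_{e^{-L}}^{1/2}$. For $\|t\|\le e^{-2L}$ we have
$$\|U(\cdot+t)-e(\beta(t,y))U\|_{\ell^2}\ll\|y\|+o(1).$$
By Plancherel and averaging, some character $\xi$ is within $1/100$ of $\beta(\cdot,y)$ with $\mu_{e^{-3L}}$-probability at least $9/10$. Every $t$ with $\|t\|\le e^{-3L}/10$ is a difference of two such points. Repeated doubling now gives $|\xi(t)-\beta(t,y)|\ll e^{3L}\|t\|+\|y\|$. Set $\beta^\top(y,\cdot)=\xi$. After a last rescaling, the required inequalities are trivial outside the ranges considered. ∎

## 5. Two Matrix Inequalities

We view kernels on products of finite probability spaces as operators on $L^2$. The norm $\|X\|_{S_3}$ is the $\ell^3$ norm of the singular values, while $\|X\|_s$ is the $L^s$ norm of the entries. We use Hölder's inequality for Schatten norms, and the following inequality of Ball, Carlen and Lieb [1]:
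$$\|X+Y\|_{S_3}^2+\|X-Y\|_{S_3}^2\le2\|X\|_{S_3}^2+4\|Y\|_{S_3}^2.\tag{3}$$
Taking block-diagonal matrices, it also holds for the norm $(\mathbf E_z\|X_z\|_{S_3}^3)^{1/3}$.

**Lemma 5.1.** *Let $\nu_1(z,u)$ and $\nu_2(z,v)$ be quasirandom. For a tame family of real kernels $Y_z(u,v)$, put*
$$\mathcal N(Y)=\big(\mathbf E_z\|\nu_1^{1/2}Y_z\nu_2^{1/2}\|_{S_3}^3\big)^{1/3},\qquad\overline Y=\mathbf E_z\,\nu_1\nu_2Y_z.$$
*For $0<\gamma<1$, up to a negligible error,*
$$\mathcal N\big((1+\gamma)\overline Y-\gamma Y\big)\le(1+8\gamma^2)\mathcal N(Y).$$

*Proof.* Let $\eta$ be a negligible bound for the quasirandomness errors against $1$-bounded functions. Write $\overline Y=\sum\sigma_k\phi_k\otimes\psi_k$, and discard the singular values below $\eta^{1/100}$. The discarded part has negligible operator norm and moderately bounded Hilbert–Schmidt norm. It is therefore negligible in $S_3$, even after weighting.

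Up to moderate factors, at most $\eta^{-1/50}$ terms remain, and their singular functions are bounded by $\eta^{-1/100}$. Hence, outside a negligible set of $z$, the Gram matrices of $(\nu_1^{1/2}\phi_k)$ and $(\nu_2^{1/2}\psi_k)$ are within $\eta^{1/4}$ of the identity.

We suppress negligible errors from now on. We have $\mathcal N(\overline Y)=\|\sigma\|_3$. The tame kernel $Z=\sum\sigma_k^2\phi_k\otimes\psi_k$ defines a functional $Y'\mapsto\mathbf E_z\langle\nu_1\nu_2Y_z',Z\rangle$ of norm $\|\sigma\|_3^2$. It takes the value $\|\sigma\|_3^3$ at both $Y$ and $\overline Y$.

Writing $D=Y-\overline Y$, we deduce that $\mathcal N(\overline Y)$ is at most both $\mathcal N(Y)$ and $\mathcal N(\overline Y+\gamma D)$. By (3),
$$\mathcal N(\overline Y-\gamma D)^2\le\mathcal N(\overline Y)^2+4\gamma^2\mathcal N(D)^2\le(1+16\gamma^2)\mathcal N(Y)^2.\qquad∎$$

**Lemma 5.2.** *Let $\nu$ be quasirandom and $0\le X\le e^p\nu$, where $L\le p\le P^{O(1)}$. Suppose $X$ has mean at most $\beta\ge1$ on every rectangle whose sides have measure at least $e^{-100p^2}$. Then $\|X\|_{S_3}\ll\beta$.*

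*Proof.* Take an even $s\in[p,2p]$. For a set $S$ of measure at least $e^{-100p^2}$, let $\phi_S=\mathbf E_{u\in S}X(u,\cdot)$. This function exceeds $\beta$ with probability below $e^{-100p^2}$, and exceeds $2e^p$ with negligible probability. So $\|\phi_S\|_s\le2\beta$. Likewise $D(u)=1+\mathbf E_vX(u,v)$ has $\|D\|_s\ll\beta$.

Outside a negligible set of $u$, the quantity
$$\mathbf E_{u_1,\dots,u_s}\Big|\Big\langle\nu(u,\cdot)-1,\prod_iX(u_i,\cdot)\Big\rangle\Big|$$
is negligible. For these $u$, we have $\langle\nu(u,\cdot),\phi_S^s\rangle\le(3\beta)^s$ for all such $S$ at once. Hölder's inequality gives
$$\mathbf E_{u'\in S}XX^*(u,u')=\langle X(u,\cdot),\phi_S\rangle\ll\beta D(u).$$
Also $XX^*\le2e^{2p}$ outside a negligible set. Hence $\|XX^*\|_s\ll\beta^2$, and similarly $\|X^*X\|_s\ll\beta^2$.

Write $X=U|X|$ and $Z=XU^*X$, so that $\|X\|_{S_3}^3=\langle X,Z\rangle$. Since $Z(u,v)=\langle X(u,\cdot),U^*X(\cdot,v)\rangle$, we have
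$$\mathbf EZ^s=\big\langle\mathbf E_uX(u,\cdot)^{\otimes s},\mathbf E_v(U^*X(\cdot,v))^{\otimes s}\big\rangle\le\|XX^*\|_s^{s/2}\|X^*X\|_s^{s/2}.$$
The same factorisation shows that $\langle\nu-1,Z^s\rangle$ is negligible, because $\nu-1$ has negligible operator norm. Finally,
$$\langle X,Z\rangle\le(\mathbf EX)^{1-1/s}\big(e^p\langle\nu,Z^s\rangle\big)^{1/s}\ll\beta^3.\qquad∎$$

## 6. Proof of the Main Theorem

A *copy* of $A\subset G$ is a set $\{x:x_0+kx\in A\}$ with $k\in(\mathbf Z/N\mathbf Z)^\times$. Copies of pattern-free sets are pattern-free. Put $\kappa=e^{-2L}$ and
$$\varepsilon_3=1/2,\qquad\varepsilon_{j-1}=\varepsilon_j^2/1000,\qquad\varepsilon=\varepsilon_0/10.$$

**Definition 6.1.** A *frame* consists of a balanced gauge, a system $b$ of size $m$, and a width $0<\rho\le1$. We say that $A$ has *density $\alpha$ and margin $\tau>0$* on the frame if there are a copy $A'$, a $\rho$-weight $W$ and $\ell\in\widehat G^m$ such that
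$$\mathbf E_{x\sim\mu_{\kappa\rho}}(1_{A'}(x)-\alpha)W(Q(x)+\ell(x))\ge\tau.$$

Localisation preserves this form of inequality, at the cost of a factor $1-o(1)$ in $\alpha$. Indeed, $Q(x_0+x)-Q(x)$ is affine up to an error $o(\rho)$. A finer scale than $\kappa\rho$ can be absorbed by rescaling the gauge.

**Proposition 6.2.** *Let $A$ be pattern-free, with density $\alpha\ge e^{-L}$ and margin $\tau$ on a frame whose rank and height are at most $D$. Put*
$$P=L+m+\log(1/\rho),\qquad T=(P+\log(1/\tau))^{C_0},$$
*where $C_0$ is a large absolute constant. If $\log N\ge(D+T)^{C_0}$, then $A$ has density $(1+\varepsilon)\alpha$ and margin $\tau'$ on a frame with*
$$m'\le m+L^{O(1)},\qquad\rho'\ge\rho e^{-L^{O(1)}},\qquad\tau'\ge e^{-P^{O(1)}},\qquad D'\le D+T^{O(1)}.$$

*Proof.* **Step 1: a random pattern.** Make $b$ generic by Lemma 4.3, and localise to the scale $r=e^{-4T}$. After passing to a copy, $A$ has measure at least $(1-o(1))\alpha$ for a variable $w$ whose law is proportional to $\mu_r(w)W(Q(w)+\ell(w))$. This law is $O(\mu_r/\tau)$, so negligible sets remain negligible. Below, $\ell(x)$ also stands for the list of its restrictions to the $d$ coordinates.

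Put $\omega_i(\theta)=\exp(-|\theta|/(\rho\kappa^i))$. Given $w$, choose independent $z,x_1,x_2,x_3$, with laws proportional to
$$\mu_{\kappa r}(z)\,\omega_1(b(w,z),\ell(z))\,\omega_2(Q(z)),\qquad\mu_{\kappa^2r}(x_k)\,\omega_2(b(w,x_k),\ell(x_k))\,\omega_5(Q(x_k)).$$
The normalising constants are moderate, by (G2) and (2). By Lemma 4.4(1), they are within a negligible error of fixed constants, outside a negligible set of $w$.

For $\{j,k,l\}=\{1,2,3\}$ with $k<l$, write $u=(M_j-M_k)x_k$ and $v=(M_j-M_l)x_l$. The points
$$\zeta_0=w-n\sum_kM_kx_k,\qquad\zeta_j=w+M_jz+n(u+v)$$
form a pattern (1), with $h=z+n\sum_kx_k$. Let $\nu_k(z,x_k)$ and $\nu_{kl}(x_k,x_l)$ be the quasirandom normalisations of $\omega_3(b(z,x_k))$ and $\omega_4(2b(u,v))$. Write $\mathbf E_w$ for expectation given $w$, weighted by these six kernels. Its total mass is $1$, up to a negligible error. Almost surely, the argument of each $\omega_i$ has size at most $e^{L/2}\rho\kappa^i$.

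Put $\alpha_j(w)=\mathbf E_w1_A(\zeta_j)$. Since the widths are nested, replacing $w$ by $\zeta_j$ almost surely changes the product of all the unnormalised weights by a factor $1+o(1)$. So each $\alpha_j$ has average at least $(1-o(1))\alpha$.

Suppose some $\alpha_j(w)\ge(1+2\varepsilon)\alpha$. Fix all variables but one, $x$, taking $x=z$ if $j\ge1$ and $x=x_1$ if $j=0$. We can do this so that $1_A-(1+3\varepsilon/2)\alpha$ retains a moderate weighted mean. Now $\zeta_j=x_*+Cx$, and the weights depend on $Q(x)$ and on $O(m)$ characters. Add these characters to the gauge, and localise $x$ as $x_0+n^2C^{-1}x'$. This gives the conclusion of the proposition.

We may therefore fix $w$ with $(1-7\varepsilon)\alpha\le\alpha_j(w)\le2\alpha$ for all four $j$. Put $f=1_A/\alpha$ and
$$\overline f_j(x_k,x_l)=\mathbf E_z\,\nu_k\nu_lf(\zeta_j).$$
Shifting $z$ by $nM_j^{-1}(u+v)$ again changes the weights by a factor $1+o(1)$, and it replaces $\zeta_j$ by $w+M_jz$. Quasirandomness then removes $\nu_k\nu_l$. Thus, outside a set of negligible weighted measure,
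$$\overline f_j=(1+o(1))\alpha_j/\alpha\ge1-\varepsilon_0.\tag{4}$$

**Step 2: from a deficit to a surplus.** Define
$$\Lambda_j=\alpha_0^{-1}\mathbf E_w1_A(\zeta_0)\prod_{1\le i\le j}f(\zeta_i).$$
Then $\Lambda_0=1$. Only $h=0$ contributes to $\Lambda_3$, so $\Lambda_3$ is negligible, by (G2) and the lower bound on $N$. Let $j_0\ge1$ be the least index with $\Lambda_{j_0}\le1-\varepsilon_{j_0}$, and put $\gamma=\varepsilon_{j_0}/32$.

Set $g_j=f(\zeta_j)$ for $j<j_0$, set $g_j=1$ for $j>j_0$, and set
$$g_{j_0}=(1+\gamma)\overline f_{j_0}-\gamma f(\zeta_{j_0}).$$
By (4),
$$\alpha_0^{-1}\mathbf E_w1_A(\zeta_0)g_1g_2g_3\ge(1+\gamma)(1-2\varepsilon_{j_0-1})-\gamma(1-\varepsilon_{j_0})-o(1)\ge1+28\gamma^2.$$

The point $\zeta_0$ does not depend on $z$. For even $q$, Hölder's inequality therefore gives
$$\mathbf E_{x_1,x_2,x_3}\,\nu_{12}\nu_{13}\nu_{23}\big(\mathbf E_z\nu_1\nu_2\nu_3g_1g_2g_3\big)^q\ge\frac\alpha2(1+28\gamma^2)^q.$$
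Expand the power using $z_1,\dots,z_q$. The left side is the expected trace of the cyclic product of the three kernels
$$X(x_k,x_l)=\nu_{kl}\prod_{i\le q}\nu_k(z_i,x_k)^{1/2}\nu_l(z_i,x_l)^{1/2}g_j(x_k,x_l,z_i).$$
It is at most the product of their norms $(\mathbf E\|X\|_{S_3}^3)^{1/3}$.

Apply Lemma 5.1 in each $z_i$ in turn. This replaces $g_{j_0}$ by $f(\zeta_{j_0})$, at the cost of a factor $(1+8\gamma^2)^q$. Take $q$ to be a large constant multiple of $L$, and put $K=(1+6\gamma^2)^q$. For one index $j$, and a set of $(z_i)$ of moderate measure, we obtain $\|X\|_{S_3}\ge K/2$.

**Step 3: a rectangle.** Fix such a tuple, outside a negligible set, and write
$$F(y)=\prod_{i\le q}g(w+M_jz_i+ny),\qquad g\in\{f,1\}.$$
Absorb $\prod_i\nu_k(z_i,x_k)$ into the law of $x_k$, and do likewise for $x_l$. The total masses change negligibly, and the kernel becomes $\nu_{kl}F(u+v)\le e^{qL}\nu_{kl}$. By Lemma 5.2, it has mean $\gg K$ on a rectangle $S\times S'$ whose sides have measure at least $e^{-p}$, where $qL\le p=L^{O(1)}$.

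By Lemma 4.4(3), we may replace $\omega_4(2b(u,v))$ by $\omega_4^\sharp(Q(u+v)-Q(u)-Q(v))$. The weights $\omega_5$ allow us to drop $Q(u)$ and $Q(v)$. Thus $\nu_{kl}$ is replaced by $(1+o(1))\nu(u+v)$, with $\nu$ flat. The normalisation follows by making the same replacement with $F=1$ and full sides. Writing $\Phi=\nu F$, we have
$$0\le\Phi\le e^p\nu,\qquad\mathbf E_{S\times S'}\Phi(u+v)\gg K.\tag{5}$$

**Step 4: few new frequencies.** Let $\pi,\pi'$ be the laws of $u,v$ with the factors $\omega_5$ omitted. They are the measures of gauges at most $e^{-L}$ times
$$\|y\|_z=e^{2L}\left(\frac{\|y/n\|}{\kappa^2r}+\frac{|b(w,y/n)|+|\ell(y/n)|+\sum_i|b(z_i,y/n)|}{\kappa^3\rho}\right).$$
We claim that any $\Phi$ satisfying (5) has mean $\gg K$ on an $L^{O(1)}$-cell of $\|\cdot\|_z$.

Let $\phi(u)=\mathbf E_{v\in S'}\Phi(u+v)$, and take an integer $s\asymp p$. By Hölder's inequality, $\phi$ has $L^s$ norm $\gg K$. By (2), the same holds for $\pi$. Quasirandomness gives $\phi\le2e^p$ outside a negligible set. So $\phi\gg K$ on a set of small points of $\pi$-measure at least $e^{-p_1}$, where $p\le p_1=L^{O(1)}$.

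Localise this set to $\|\cdot\|_z$, and take an $R$-spread piece $\sigma\le2e^{p_1}$ on a cell $u_1+\mu^{(1)}$. We choose $R=L^{O(1)}$ below.

The same moment argument applies to $\phi'(v)=\mathbf E_{t\sim\mu^{(1)}}\sigma(t)\Phi(u_1+t+v)$. It shows that $\phi'\gg K$ on a set of $\pi'$-measure $\exp(-L^{O(1)})$, with a bound independent of $R$. Localise this set to a translate $v_1+\mu^{(1)}_{e^{-L}}$, and let $v$ have the conditional law on it. By (G1), the function $\psi(t)=\mathbf E_v\sigma(t-v+v_1)$ satisfies
$$\mathbf E_{t\sim\mu^{(1)}}\psi(t)\Phi(u_1+v_1+t)\gg K.$$

If $R$ is a large enough power of $L$, Lemma 3.4 and spreadness force $\mu^{(1)}(\psi>4)\le e^{-2p_1s}$. Hence $\|\psi\|_s\le5$. By (2), $\mathbf E\,\nu(u_1+v_1+t)\psi(t)^s\le6^s$. Hölder's inequality now gives $\mathbf E\,\Phi(u_1+v_1+t)\gg K$, proving the claim.

**Step 5: a common centre.** For a large $p_2=L^{O(1)}$, consider the measures $\mu'$ of the gauges
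$$e^{p_2}\Big(\|y\|_z+\sum_{k\le p_2}|\xi_k(y)|\Big).$$
Call a small point $y_0$ *good* if $\mathbf E_{\mu'}\Phi(y_0+\cdot)\ge c_1K$ for one of them, where $c_1$ is a small constant.

Good points have moderate measure for the law of $u+v$ with $x_k,x_l\sim\mu_{\kappa^2r}$. Otherwise (5) would persist for the restriction $\Phi'$ of $\Phi$ to the small points that are not good. Step 4 would give a cell $\tilde\mu$ on which $\Phi'$ has mean $\gg K$. Choose $\mu'$ at least $e^L$ times finer than this cell. Convolution by $\mu'$ is positive semidefinite. Cauchy–Schwarz for this form, applied to $\Phi'\tilde\mu^{1/2}$ and $\tilde\mu^{1/2}$, gives
$$\mathbf E_{\tilde\mu}\big[\Phi'\cdot(\Phi'*\mu')\big]\ge(1-o(1))(\mathbf E_{\tilde\mu}\Phi')^2.$$
Some point of the support of $\Phi'$ is then good, a contradiction.

At a good point, $\nu$ has $\mu'$-mean $1+o(1)$, by (2). Insert the $q$ factors of $F$ one at a time. Let $i$ be the first index at which the mean reaches $(1+5\gamma^2)^i$ times its initial value. With $\beta=1+4\gamma^2$, we get
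$$\mathbf E_{y\sim y_0+\mu'}\big(g(w+M_jz_i+ny)-\beta\big)\,\nu(y)\prod_{i'<i}g(w+M_jz_{i'}+ny)\gg1.$$
In particular $g=f$. By Fubini's theorem, fix $i$, $y_0$ and the other $z_{i'}$ so that this holds for a set of $z_i$ of moderate $\mu_{\kappa r}$-measure.

We shall repeatedly *freeze* a function of one variable that has $P^{O(1)}$ coordinates in $\mathbb T$ and enters through a weight. This means partitioning its range into a moderate number of tiny cubes and keeping the best one. The function may then be treated as constant, at the cost of a factor $1-o(1)$ in $\beta$.

Write $y=y_0+ny'$, localise $z_i$ as $z_*+n^2M_j^{-1}h$, and pass to the corresponding copy of $A$. Freeze $b(z_*,y')$, pigeonholing its cube over $h$. Rescale the gauge so that $h$ and $y'$ both have law $\mu$. For $h$ in a set $H$ of moderate measure, we obtain
$$\mathbf E_{y\sim\mu}(f(h+y)-\beta)J(y)\,W(b(h,y))\,\chi(\xi_h(y))\ge\eta.\tag{6}$$
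Here $\eta$ is moderate, and $0\le J\le1$ does not depend on $h$. The function $W$ is a $\rho e^{-L^{O(1)}}$-weight, $\xi_h\in\widehat G^{p_2}$, and $\chi(\theta)=\exp(-e^{p_2}|\theta|)$. The errors in the bilinearity of $b$ remain negligible at this scale.

**Step 6: linearisation.** Convolve $\chi$ with the probability density proportional to $\prod_k\cos^{2D_0}(\pi\theta_k)$, where $D_0=\lceil e^{3p_2}\rceil$. This changes it by a factor $1+o(1)$, up to an error that can be ignored. It becomes a trigonometric polynomial of degree $e^{L^{O(1)}}$, and it remains an $e^{-p_2}$-weight. Approximate $W$ uniformly, to within $\eta e^{-2L}$, by a Fejér mean of moderate degree.

Call a frequency $\mathbf k$ of $\chi$ *significant* for $h$ if, for some frequency $c$ of this mean,
$$\big|\mathbf E_y(f(h+y)-\beta)J(y)e\big(\mathbf k\cdot\xi_h(y)+c\cdot b(h,y)\big)\big|\ge\eta'.$$
Choose $\eta'$ moderate and so small that the other frequencies contribute at most $\eta/10$ in total absolute value.

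The lattice generated by the significant frequencies is generated by $s=L^{O(1)}$ of them, say $\mathbf k_1,\dots,\mathbf k_s$. Indeed, first choose a rational basis; each further generator at least halves an index that is at most $e^{L^{O(1)}}$. Let $c_1,\dots,c_s$ be their companion frequencies. By pigeonholing, we may assume that these data do not depend on $h$.

Average $\chi$ over translations by the annihilator of this lattice. All significant terms survive, so (6) persists with $\eta/4$. The new function has the form $\chi'(\mathbf k_1\cdot\theta,\dots,\mathbf k_s\cdot\theta)$. By Cramer's rule, the distance from $\theta$ to the annihilator is at most $e^{L^{O(1)}}\max_j|\mathbf k_j\cdot\theta|$. Lipschitz extension therefore lets us take $\chi'$ to be an $e^{-L^{O(1)}}$-weight on $\mathbb T^s$.

Apply Lemma 4.5, with parameter $P^{O(1)}$, to $\varphi_j(h)=\mathbf k_j\cdot\xi_h+c_j\cdot b(h,\cdot)$. Adjoin to $b$ the coordinate forms of $\Phi_j-c_j\cdot b$ and their transposes. After rescaling the gauge, we get a system $b'$ of size $m+L^{O(1)}$. Write $Q'(x)=b'(x,x)$, and make $b'$ generic by Lemma 4.3.

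Sum (6) over $h\in H'$. Localise $h=h_0+2t$ and $y=y_1+2y'$, with $t,y'$ at the new scale $e^{-4T}$. By Lemma 4.5, each argument of $W$ and $\chi'$ is, up to a negligible error, a sum of three terms: a bounded integer combination of the entries of $4b'(t,y')$, a function of $t$, and a function of $y'$.

Freeze the last two terms, together with $Q'(t)$ and $Q'(y')$. Apply Lemma 4.4(3), and use
$$b'(t,y')+b'(y',t)\approx Q'(t+y')-Q'(t)-Q'(y').$$
After passing to another copy of $A$, we obtain
$$\mathbf E\,a(t)a'(y')\big(f(t+y')-(1+3\gamma^2)\big)W'(Q'(t+y'))\ge\eta''.\tag{7}$$
Here $\eta''$ is moderate, $0\le a,a'\le1$, and $W'$ is a $\rho e^{-L^{O(1)}}$-weight.

**Step 7: the increment.** Let $\lambda'$ be the constant of Lemma 4.4(2) for $W'$. By (7), the quantities $\lambda'$, $\mathbf Ea$ and $\mathbf Ea'$ are moderate. Thus $\nu'=W'(Q')/\lambda'$ is flat. Under the laws tilted by $a$ and $a'$, the mean of $(f\nu')(t+y')$ is at least $1+3\gamma^2$.

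Since $\varepsilon\le\gamma^2/9$, Lemma 3.4 gives a $P^{O(1)}$-cell on which $f\nu'$ has mean at least $1+2\gamma^2$. Its centre is small, as we may first restrict $f\nu'$ to small points. By (2), $\nu'$ has mean $1+o(1)$ on this cell. Localise to a balanced gauge and recentre. This gives density $(1+\varepsilon)\alpha$ with a moderate margin. All the enlargements together cost $T^{O(1)}$. ∎

*Proof of Theorem 2.1.* **Iterative construction.** Suppose that $A$ is pattern-free and has density at least $2e^{-L}$. Start with the empty system, $\rho=1$, and the balanced gauge given by one nonzero character. By averaging over translates, $A$ has density $e^{-L}$ and margin $e^{-L}$ on this frame. Apply Proposition 6.2 repeatedly.

**Analysis of the iteration.** During the first $\lceil2L/\varepsilon\rceil$ steps, $m$ and $\log(1/\rho)$ grow by at most $L^{O(1)}$ per step. So $P\le L^{O(1)}$ throughout. It follows in turn that $\log(1/\tau)$, $T$ and $D$ are at most $L^{O(1)}$. None of these exponents depends on $C$. This verifies the convention in Notation 3.1.

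**Concluding the proof.** If $C$ is large enough, then $\log N=L^C\ge(D+T)^{C_0}$ at each of these steps. The density therefore reaches $(1+\varepsilon)^{2L/\varepsilon}e^{-L}>1$, which is impossible. ∎
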